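# The Melnikov Problem for PDE's at Arbitrary Amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct quasi-periodic solutions with any number of frequencies for the nonlinear wave equation on the circle and for the nonlinear beam equation on tori of any dimension. No external parameter is used, and neither the solutions nor the nonlinearity are assumed small. The nonlinearity is any real analytic function $f$ for which $\ddot U+f(U)=0$ has a non-isochronous family of periodic orbits. The usual twist computation is replaced by a rigidity property of Hill's equation.

## 1. Introduction

This paper concerns finite dimensional invariant tori of

$$\partial_t^2u+(-\Delta)^\gamma u+f(u)=0,\qquad x\in\mathbb T^D=\mathbb R^D/2\pi\mathbb Z^D, \tag{1.1}$$

in two cases: the wave equation, $\gamma=D=1$, and the beam equation, $\gamma=2$ with $D$ arbitrary. Any mass term is included in $f$.

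The persistence of such tori, the Melnikov problem, was first solved for wave equations by Kuksin and Wayne [K1, W], with the help of external parameters. Pöschel [P2] treated $f(u)=mu+u^3+\dots$, $m>0$, by extracting parameters from the Birkhoff normal form at the origin. Periodic boundary conditions, for which the normal frequencies are double, were handled in [CW, B, CY], and by a renormalization group method by Bricmont, Kupiainen and Schenkel [BKS]. For $D\ge2$, see [BB, Wa] for the wave equation and [GY, EGK] for the beam equation.

These works deal with small solutions or small nonlinearities. Those without external parameters rest on a twist condition, computed from the first Taylor coefficients of $f$. Large tori are known for small perturbations of integrable PDE's [K2, BKM]. The closest result to ours is that of Yuan [Y], who treated the wave equation with $f(u)=u^3$ by using a spatially constant oscillation as a substitute for the missing mass. For that scale invariant equation, his solutions can be rescaled to large ones.

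We borrow Yuan's starting point and show that the restrictions on the amplitude, the mass and the Taylor coefficients can all be dropped.

Let $f=F'$ be real analytic on an interval, and suppose that $\ddot U+f(U)=0$ has a nonconstant periodic solution. Action-angle variables give a real analytic family of solutions

$$U(t)=v(\omega_0(\xi)t,\xi),$$

where $v(\cdot,\xi)$ has minimal period $2\pi$, $\xi$ is the action, $h(\xi)$ is the energy, and $\omega_0=h'>0$. We let $\xi$ vary in a compact interval $\mathcal I$ of positive length and make two hypotheses.

**(H1) Anharmonicity.** The function $\omega_0$ is not constant.

**(H2) Excited modes.** The vectors $j_1,\dots,j_d\in\mathbb Z^D\setminus\{0\}$ have distinct lengths. For $i\ne i'$ and either sign, no $m\in\mathbb Z^D\setminus\{0\}$ satisfies both $|j_i+m|=|j_i|$ and $|j_{i'}\pm m|=|j_{i'}|$.

Only (H1) concerns the equation. For $D=1$, (H2) just asks for distinct lengths. In general, once $j_1,\dots,j_{i-1}$ are chosen, $j_i$ must avoid finitely many spheres and hyperplanes. Hence (H2) can be met for every $d$, by vectors spanning $\mathbb R^D$ if $d\ge D$.

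Integrals over $\mathbb T^D$ are normalized, and the energy of a solution is $\int\frac12u_t^2+\frac12u(-\Delta)^\gamma u+F(u)$.

**Theorem 1.1.** *Assume (H1) and (H2). There are constants $N_0,A_0,C,s>0$ such that the following holds for all integers $N\ge N_0$, all $0<\delta\le N^{-A_0}$ and all $a\in[1,2]^d$. There is a compact set $\mathcal I^*\subset\mathcal I$ with $\operatorname{meas}(\mathcal I\setminus\mathcal I^*)\le1/N$ such that, for $\xi\in\mathcal I^*$, equation (1.1) has a real analytic solution*

$$u(t,x)=(\mathcal U_0+\delta\,\mathcal U_1)\bigl(\omega_0^*t,\ \omega_1^*t-Nj_1\cdot x,\ \dots,\ \omega_d^*t-Nj_d\cdot x\bigr). \tag{1.2}$$

*Here $\omega^*\in\mathbb R^{d+1}$ is Diophantine, $\mathcal U_0$ and $\mathcal U_1$ are functions on $\mathbb T^{d+1}$, the term $\mathcal U_0$ gives the spatial mean of $u$, and for $|\operatorname{Im}\varphi|<s$,*

$$|\mathcal U_0(\varphi)-v(\varphi_0,\xi)|+\Bigl|\mathcal U_1(\varphi)-\sum_{i=1}^da_i\cos\varphi_i\Bigr|\le\frac CN. \tag{1.3}$$

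*This remains true if $f$ is replaced in (1.1) by $f+g$, where $g$ is real analytic and $|g|\le\delta^3$ on a fixed convex complex neighborhood of the range of $v$. For $g=0$, the energy of $u$ is the restriction to $\mathcal I^*$ of a function within $1/N$ of $h$ in $C^1(\mathcal I)$.*

By (1.3), each harmonic $e^{i\varphi_0},\dots,e^{i\varphi_d}$ occurs in (1.2). The orbit therefore fills a torus of dimension exactly $d+1$.

The spatial mean of $u$ renormalizes the frequency $p=|n|^\gamma$ of the $n$-th mode into the Floquet exponent of a Hill equation, with an expansion $p+\sum m_r(\xi)p^{-r}$. Only one parameter, $\xi$, is available to avoid all resonances, and the functions $m_r$ are not explicit. The main new point, Proposition 3.1, is that they always span a space of infinite dimension. Otherwise the Hill operators would be isospectral, and this would contradict (H1).

From this we derive a nondegeneracy condition of Rüssmann type [R], with constants polynomial in $N$. Such conditions were introduced for PDE's in [BBM], with the mass as parameter. We also need a KAM threshold that is polynomial in these constants, so we carry out the iteration in full. It follows Pöschel's scheme [P1]. As in [GY], conservation of momentum takes care of the multiple normal frequencies.

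The theorem has limitations. The tori have spatial period $2\pi/N$, and their oscillating part is small relative to their mean, although both can be arbitrarily large. Isochronous oscillators and the wave equation with $D\ge2$ are not treated.

Section 2 contains applications. Section 3 establishes the nondegeneracy of the frequencies. Section 4 introduces the spaces and the normal form. The inductive bounds are proved in Section 5 and the measure estimate in Section 6. Theorem 1.1 is proved in Section 7, and two lemmas are deferred to the Appendix.

## 2. Large Solutions of the Wave and Beam Equations

**Theorem 2.1.** *Let $f$ be a polynomial of degree $2k+1\ge3$ with positive leading coefficient.*

*(a) Almost every energy level of (1.1) above the largest critical value of $F$ contains, for every $d\ge1$, an analytic quasi-periodic solution with $d+1$ independent frequencies.*

*(b) For every $d\ge1$ there is $c>0$ such that, for a sequence $\lambda\to\infty$, (1.1) has an analytic quasi-periodic solution with $d+1$ independent frequencies and the following properties. Each of its $d+1$ fundamental harmonics has amplitude between $c\lambda$ and $\lambda/c$, and the time average of $\int F(u)$ is at least $c$ times the energy.*

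For $f(u)=mu+u^3$, with any $m\in\mathbb R$, part (a) covers almost every positive energy. The last property in (b) says that the nonlinear term stays comparable to the linear ones as the amplitude grows.

**Proof.** Above the critical values of $F$, the oscillator has a single analytic family of periodic orbits. Their period tends to zero as the energy tends to infinity, so (H1) holds on every interval $\mathcal I$. By the last assertion of Theorem 1.1, the energies of the solutions (1.2) cover $h(\mathcal I)$ up to a set of measure $O(1/N)$. Letting $N\to\infty$ and taking countable unions gives (a).

For (b), let $L$ be a large integer, $\lambda=L^{\gamma/k}$, and $u(t,x)=\lambda w(L^\gamma t,Lx)$. Then $u$ solves (1.1) if $w$ solves it with the nonlinearity

$$\lambda^{-2k-1}f(\lambda w)=c_0w^{2k+1}+O(1/\lambda).$$

Apply Theorem 1.1 to $c_0w^{2k+1}$, fixing $\delta$ and $N>1/|\mathcal I|$. For large $L$, the remainder is an allowed perturbation $g$. The amplitudes are then given by (1.3). The energy and the average of $\int F(u)$ are both comparable to $\lambda^{2k+2}$. ∎

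Theorem 1.1 also applies at small amplitude. If $f(u)=u^{2k+1}+O(u^{2k+2})$ with $k\ge1$, the period of the oscillator diverges at the origin, so (H1) holds. For every such massless wave or beam equation, the origin is therefore accumulated by invariant tori of every dimension.

## 3. The Renormalized Frequencies

Set $p_n=|n|^\gamma$, which is an integer. Write $q(\varphi,\xi)=f'(v(\varphi,\xi))$ and $\partial=\omega_0(\xi)\partial_\varphi$, and let $\langle\cdot\rangle$ be the mean over $\varphi\in\mathbb T$. Linearizing (1.1) at $U$ gives, for the $n$-th mode and $p=p_n$,

$$\ddot y+\bigl(p^2+q(\omega_0t,\xi)\bigr)y=0. \tag{3.1}$$

The substitution $y=\exp\bigl(i\int(p+\phi)\,dt\bigr)$ turns (3.1) into

$$2p\phi+\phi^2-i\partial\phi=q. \tag{3.2}$$

This equation has the formal solution $\phi=\sum_{r\ge1}w_rp^{-r}$, where

$$2w_1=q,\qquad 2w_{r+1}=i\partial w_r-\sum_{r'+r''=r}w_{r'}w_{r''}. \tag{3.3}$$

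Put $m_r(\xi)=\langle w_r\rangle$. Up to normalization, the nonzero $m_r$ are the KdV integrals of $q$. They are analytic in $\xi$. They are also real: as formal series in real $p$, the imaginary part of (3.2) reads $\operatorname{Im}\phi=\frac12\partial\log(1+p^{-1}\operatorname{Re}\phi)$, which has mean zero.

**Proposition 3.1.** *Under (H1), the functions $m_r$, $r\ge1$, span an infinite dimensional space of functions on $\mathcal I$.*

The proof uses the following lemma, proved in the Appendix.

**Lemma 3.2.** *There are $p_*,c,C>0$ such that, for $\xi\in\mathcal I$ and $\operatorname{Im}p\ge p_*$, equation (3.2) has a periodic solution $\phi_\xi(p)$, holomorphic in $p$, with $|\phi_\xi|\le1<p_*$ and*

$$\Bigl|\langle\phi_\xi(p)\rangle-\sum_{r\le c|p|}m_r(\xi)p^{-r}\Bigr|\le Ce^{-c|p|/2}.$$

We also use classical facts on Hill's equation [MW, JM]. Let $\Gamma_\xi(\lambda)\ge0$ be the Lyapunov exponent of (3.1) at $p^2=\lambda\in\mathbb C$.

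- The function $\Gamma_\xi$ is continuous, vanishes exactly on the spectrum $\Sigma_\xi\subset\mathbb R$, and is harmonic elsewhere. Moreover, $\Gamma_\xi(\lambda)-|\operatorname{Im}\sqrt\lambda|\to0$ as $|\lambda|\to\infty$.
- The spectrum is the closure of the set of real $\lambda$ at which the trace of the monodromy lies in $(-2,2)$.
- For $\operatorname{Im}\lambda>0$, $\Gamma_\xi$ is the imaginary part of a holomorphic function which is continuous up to $\mathbb R$. On $\mathbb R$, the real part of this function is the rotation number, that is, $\pi$ times the density of zeros of a nonzero real solution. The rotation number vanishes below the spectrum.

**Proof of Proposition 3.1.** Suppose that the span is finite dimensional. Then there are finitely many points $\xi_j$ and real analytic functions $c_j$ such that

$$m_r(\xi)=\sum_jc_j(\xi)\,m_r(\xi_j)\quad\text{for all } r \text{ and } \xi.$$

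By Lemma 3.2, the function $\langle\phi_\xi(p)\rangle-\sum_jc_j(\xi)\langle\phi_{\xi_j}(p)\rangle$ is bounded and holomorphic in a half-plane, and decays exponentially along its boundary. Its logarithmic integral diverges, so it vanishes identically.

For $\operatorname{Im}p\ge p_*$, the solution $\exp(i\int(p+\phi_\xi))$ is the decaying Floquet solution. Thus $\Gamma_\xi(p^2)=\operatorname{Im}(p+\langle\phi_\xi\rangle)$, and

$$\Gamma_\xi(p^2)-\operatorname{Im}p=\sum_jc_j(\xi)\bigl(\Gamma_{\xi_j}(p^2)-\operatorname{Im}p\bigr).$$

Both sides are harmonic in the open first quadrant and continuous on its closure, so the identity holds on the closed quadrant. Consequently, $\xi\mapsto\Gamma_\xi(\lambda)$ is real analytic for every real $\lambda$.

Suppose the trace of the monodromy lies in $(-2,2)$ at $(\lambda,\xi)$. Then $\Gamma_{\xi'}(\lambda)=0$ for $\xi'$ near $\xi$, and hence for all $\xi'\in\mathcal I$. Taking closures, we find that $\Sigma_\xi=\Sigma$ does not depend on $\xi$.

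The difference $\Gamma_\xi-\Gamma_{\xi'}$ is harmonic off $\Sigma$, and vanishes on $\Sigma$ and at infinity. By the maximum principle it is zero. The two rotation numbers therefore differ by a constant, and this constant is zero since both vanish below $\Sigma$.

At $\lambda=0$, equation (3.1) has the solution $\dot U$, with exactly two zeros per period. The rotation number at $\lambda=0$ is thus $\omega_0(\xi)$. Hence $\omega_0$ is constant, contradicting (H1). ∎

We now make this quantitative. For an integer $R$ to be chosen later, set

$$\mu(p,\xi)=p+\sum_{r=1}^Rm_r(\xi)p^{-r}.$$

Let $n_i=Nj_i$ and $\mathcal L=N\mathbb Z^D\setminus\{0,n_1,\dots,n_d\}$. The torus frequencies and the normal frequencies are

$$\omega=\bigl(\omega_0,\mu(p_{n_1}),\dots,\mu(p_{n_d})\bigr),\qquad\Omega_n=\mu(p_n),\quad n\in\mathcal L.$$

We use the $\ell^1$ norm for $k\in\mathbb Z^{d+1}$ and $l\in\mathbb Z^{\mathcal L}$. A pair $(k,l)\ne0$ is called *admissible* if $|l|\le2$ and

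$$\sum_{i=1}^dk_in_i+\sum_{n\in\mathcal L}l_nn=0. \tag{3.4}$$

From now on, constants $C$ may depend on $R$, but never on $N$, $\delta$ or $a$.

**Proposition 3.3.** *There are integers $b$, $B\ge3$ and $R_0$ such that the following holds for every $R\ge R_0$ and all $N$ large enough, depending on $R$. If $k\ne0$, and either $l=0$ or $(k,l)$ is admissible, then*

$$\max_{1\le j\le b}\bigl|\partial_\xi^j(k\cdot\omega+l\cdot\Omega)\bigr|\ge N^{-B}|k|\qquad\text{on }\mathcal I. \tag{3.5}$$

It is essential that $b$ and $B$ do not depend on $R$. We use a second lemma, also proved in the Appendix.

**Lemma 3.4.** *Let $1\le r_1<\dots<r_S\le R$ be integers. For $\alpha\le S$, let $P_\alpha(x)=x^{r_\alpha}+\sum_{r_\alpha<r\le R}c_{\alpha r}x^r$, with $|c_{\alpha r}|\le C$. If $N$ is large and $y_1,\dots,y_S$ are distinct integers in $[N,M]$, then*

$$|\det(P_\alpha(1/y_\beta))|\ge M^{-S^2-r_1-\dots-r_S}.$$

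**Proof of Proposition 3.3.** By Proposition 3.1, there are infinitely many $r$ with $m_r\notin\operatorname{span}(1,\omega_0,m_1,\dots,m_{r-1})$. Let $r_1<\dots<r_{d+2}=R_0$ be the first $d+2$ of them.

The analytic functions $\omega_0,m_{r_1},\dots,m_{r_{d+2}}$ are linearly independent modulo constants. By compactness, there is $b$ such that, at every $\xi\in\mathcal I$, the derivatives of orders $1,\dots,b$ define an injective map on their span, with a uniformly bounded left inverse.

Fix $\xi$. We obtain functionals $L_0,\dots,L_{d+2}$, dual to these $d+3$ functions, each of which is a combination of $\partial_\xi,\dots,\partial_\xi^b$ at $\xi$ with bounded coefficients. By the choice of $r_\alpha$, we have $L_\alpha m_r=0$ for $\alpha\ge1$ and $r<r_\alpha$. Hence

$$L_0\mu(y)=O(1/y),\qquad L_\alpha\mu(y)=P_\alpha(1/y)\quad(\alpha\ge1),$$

with $P_\alpha$ as in Lemma 3.4.

Collecting equal values of $p_n$, write

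$$G:=k\cdot\omega+l\cdot\Omega=k_0\omega_0+\sum_yc_y\,\mu(y).$$

The sum runs over at most $d+2$ distinct integers $y\ge N$, and the $c_y$ are integers. Let $M_0=N^3$ and $c_*=\max(|k_0|,\max_{y\le M_0}|c_y|)$.

We claim that $c_*\ge1$. Suppose not. Then $k_0=0$ and $k_i=-\sum_{|n|=|n_i|}l_n$ for $i\ge1$. Since $k\ne0$, some $n$ in the support of $l$ has $|n|=|n_i|$ for some $i$. Put $m=n-n_i\ne0$. If $|l|=1$, then (3.4) gives $m=0$, which is impossible. Otherwise $l=\sigma e_n+\sigma'e_{n'}$ with signs $\sigma,\sigma'$, and there are three cases.

- If $|n'|$ differs from all the $|n_{i'}|$, then (3.4) gives $n'=\pm m$. So $p_{n'}\le CN^2\le M_0$ and $c_{p_{n'}}=\pm1$, a contradiction.
- If $|n'|=|n_{i'}|$ with $i'\ne i$, then (3.4) gives $n'=n_{i'}\pm m$. This contradicts (H2), applied to $m/N$.
- If $|n'|=|n_i|$, then (3.4) gives $n'=n_i-\sigma\sigma'm$. For $\sigma'=-\sigma$ this means $l=0$. For $\sigma'=\sigma$, both points $n_i\pm m$ lie on the sphere of radius $|n_i|$, so $m=0$. Both are impossible.

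This proves the claim, and therefore $|k|\le(d+1)c_*+2\le(d+3)c_*$.

Let $B_0=(d+2)^2+\sum r_\alpha$ and $M_{t+1}=M_t^{B_0+1}$. At most two of the $y$ exceed $M_0$, so for some $t\in\{0,1,2\}$ none lies in $(M_t,M_{t+1}]$. The terms with $y>M_{t+1}$ contribute at most $C/M_{t+1}$ to each $L_\alpha G$.

We solve for the $c_y$ with $y\le M_t$ by Cramer's rule and Lemma 3.4, and then for $k_0$ by means of $L_0$. This gives

$$c_*\le CM_t^{B_0}\bigl(\max_\alpha|L_\alpha G|+M_{t+1}^{-1}\bigr).$$

The last term contributes $C/M_t\le c_*/2$ and can be absorbed. Since $M_t\le N^{3(B_0+1)^2}$, we obtain (3.5) with $B=3B_0(B_0+1)^2+1$. ∎

## 4. Spaces

For $Z=(z_n,\bar z_n)_{n\in\mathcal L}$, with $z_n$ and $\bar z_n$ independent complex variables, let

$$\|Z\|=\sum(|z_n|+|\bar z_n|),\qquad\|Z\|_+=\sum p_n(|z_n|+|\bar z_n|).$$

With angles $\varphi$ and actions $I$ in $\mathbb C^{d+1}$, Hamilton's equations are

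$$\dot\varphi=\partial_IH,\quad\dot I=-\partial_\varphi H,\quad\dot z=-i\partial_{\bar z}H,\quad\dot{\bar z}=i\partial_zH.$$

We denote this vector field by $X_H$ and put $\operatorname{ad}_GP=\{P,G\}=DP\cdot X_G$. Define

$$\mathcal D(s,\rho)=\{|\operatorname{Im}\varphi|<s,\ |I|<\rho^2,\ \|Z\|<\rho\}.$$

For holomorphic functions $P$ and for vectors $X$, set

$$|P|_{s,\rho}=\sup_{\mathcal D(s,\rho)}\bigl(\rho^{-2}|P|+\rho^{-1}\|\nabla_ZP\|_+\bigr),\qquad|X|_\rho=|X_\varphi|+\rho^{-2}|X_I|+\rho^{-1}\|X_Z\|.$$

A Hamiltonian is *real* if it takes real values when $\varphi,I,\xi$ are real and $\bar z$ is the conjugate of $z$. It is *invariant* if it is unchanged by the translations

$$\varphi_i\mapsto\varphi_i-n_i\cdot y\ \ (i\ge1),\qquad z_n\mapsto e^{in\cdot y}z_n,\qquad\bar z_n\mapsto e^{-in\cdot y}\bar z_n. \tag{4.1}$$

In that case each of its monomials $e^{ik\cdot\varphi}I^jz^\alpha\bar z^\beta$ satisfies (3.4) with $l=\beta-\alpha$.

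**Lemma 4.1.** *Let $0<\sigma<\min(s,1)$ and let $\sigma^{-2}|G|_{s,\rho}$ be small enough. The time one map $\Phi$ of $X_G$ sends $\mathcal D(s-\sigma,\rho/2)$ into $\mathcal D(s-\sigma/2,3\rho/4)$, and*

$$|\Phi-\mathrm{id}|_\rho\le C\sigma^{-1}|G|_{s,\rho},\qquad\sum_{j\ge1}\frac1{j!}|\operatorname{ad}_G^jP|_{s-\sigma,\rho/2}\le C\sigma^{-2}|G|_{s,\rho}|P|_{s,\rho}.$$

**Proof.** On $\mathcal D(s-\sigma/2,3\rho/4)$, Cauchy's estimate bounds $X_G$ and $\rho^{-1}D\nabla_ZG$ by $C\sigma^{-1}|G|_{s,\rho}$. This gives the claims on $\Phi$. Next,

$$\nabla_Z\{P,G\}=D(\nabla_ZP)X_G-D(\nabla_ZG)X_P.$$

Interpolate between the two domains in $j$ equal steps. By Cauchy's estimate, each bracket then costs a factor $Cj\sigma^{-2}|G|_{s,\rho}$. Since $j^j\le e^jj!$, the series is bounded as stated. ∎

We now bring (1.1), restricted to functions with Fourier support in $N\mathbb Z^D$, into this setting.

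**Proposition 4.2.** *There are $s_0,\eta_0>0$ such that the following holds for large $N$ and $\delta\le N^{-4}$. After a change of coordinates, equation (1.1), with $f$ or $f+g$, has a real invariant Hamiltonian*

$$H=e+\omega\cdot I+\sum_{n\in\mathcal L}\Omega_nz_n\bar z_n+P,\qquad|P|_{s_0,1}\le C(\delta N^3+N^{1-R}). \tag{4.2}$$

*Here $e(\xi)=O(N^4)$. All terms are holomorphic, with these bounds, for $\xi$ within $\eta_0$ of $\mathcal I$. The energy of (1.1) is $h(\xi)+\delta^2H$.*

**Proof.** Write $u=U+u'$, where $U=v(\varphi_0,J)$ is the spatial mean in action-angle variables. Let $u_n$ and $\pi_n$ be the Fourier coefficients of $u'$ and $\partial_tu'$. The energy is

$$h(J)+\tfrac12\sum_{n\ne0}\bigl(\pi_n\pi_{-n}+(p_n^2+f'(U))u_nu_{-n}\bigr)+\int F_3(U,u'),$$

where $F_3$ is the third order Taylor remainder of $F$ at $U$.

For $p=p_n\ge N$, define the following functions of $(\varphi_0,\xi)$:

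$$W=p+\sum_{r\le R}w_rp^{-r},\qquad V=\operatorname{Re}W,\qquad Y=(2V)^{-1/2}e^{i\vartheta},$$

where $\partial\vartheta=V-\mu(p)$ and $\langle\vartheta\rangle=0$. Real parts and conjugates are taken for real arguments and then continued holomorphically. On a fixed complex neighborhood,

$$Y=(2p)^{-1/2}(1+O(1/p)),\qquad W^2-i\partial W=p^2+q+O(p^{-R}).$$

The imaginary part of the last relation gives $\operatorname{Im}W=\partial V/(2V)+O(p^{-R-1})$. Therefore

$$\begin{aligned}(\partial+i\mu)Y&=iWY+O(p^{-R-1})Y,\\(\partial+i\mu)(iWY)&=-(p^2+q)Y+O(p^{-R})Y.\end{aligned} \tag{4.3}$$

Now set

$$\begin{pmatrix}u_n\\\pi_n\end{pmatrix}=S_n\begin{pmatrix}z_n\\\bar z_{-n}\end{pmatrix},\qquad S_n=\begin{pmatrix}\bar Y&Y\\-i\bar W\bar Y&iWY\end{pmatrix}. \tag{4.4}$$

For fixed $\varphi_0$ this change is canonical, because $Y\bar Y(W+\bar W)=1$. It extends to a canonical change of all variables by keeping $\varphi_0$ and putting $J=J'+Q(\varphi_0,z,\bar z)$. Here $Q$ is the quadratic Hamiltonian of the linear vector field $-S_n^{-1}\partial_{\varphi_0}S_n$, so its coefficients are $O(1/p_n)$.

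The two columns of $S_n^{-1}$ are $O(p^{1/2})$ and $O(p^{-1/2})$. By (4.3), equation (3.1) becomes $\dot z_n=-i\mu(p_n)z_n$, up to terms in $z_n,\bar z_{-n}$ with coefficients $O(p_n^{-R-1})$. In Hamiltonian form,

$$\omega_0J+\tfrac12\sum\bigl(\pi_n\pi_{-n}+(p_n^2+q)u_nu_{-n}\bigr)=\omega_0J'+\sum\mu(p_n)z_n\bar z_n+Q_R,$$

where $Q_R$ is quadratic, couples only the modes $\pm n$, and has coefficients $O(p_n^{-R-1})$.

Finally, substitute

$$J'=\xi+\delta^2I_0,\qquad z_{n_i}=\delta\sqrt{a_i^2p_{n_i}/2+I_i}\;e^{-i\varphi_i},\qquad z_n\mapsto\delta z_n\quad(n\in\mathcal L), \tag{4.5}$$

and likewise for $\bar z$. Subtracting $h(\xi)$ and dividing by $\delta^2$ gives the form (4.2), with $e=\frac12\sum a_i^2p_{n_i}\omega_i$ and

$$\delta^2P=Q_R+\bigl[h(J)-h(\xi)-\omega_0(J-\xi)\bigr]+\tfrac12(f'(U)-q)\int u'^2+\int F_3.$$

It remains to bound $P$ on $\mathcal D(s_0,1)$. There we have $|J-\xi|\le C\delta^2$ and $\|\nabla_ZJ\|_+\le C\delta^2N$. Moreover, $u'$ has norm at most $C\delta N$ in the Banach algebra with norm $\sum(1+|n|)^{\gamma/2}|u_n|$.

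Each derivative $\partial u_{\pm n}/\partial Z_n$ is $O(\delta p_n^{-1/2})$. Together with the weight of the algebra, this supplies the weight $p_n$ in $\|\cdot\|_+$. Hence the last three terms contribute at most $C\delta N^3$ to $|P|_{s_0,1}$, and $Q_R$ contributes at most $CN^{1-R}$. A primitive of $g$ of size $C\delta^3$ adds at most $C\delta$.

All the changes of variables are real, and they turn spatial translations into (4.1). ∎

## 5. Inductive Bounds

With $b$ and $B$ from Proposition 3.3, let

$$\tau_1=1+b(3d+10),\qquad\tau=1+b\bigl(3d+7+D(\tau_1+1)\bigr).$$

For a large integer $A$, starting from $s_0$, $\eta_0$ and $\rho_0=1$, define

$$K_0=N^B,\qquad K_{\nu+1}=K_\nu^{5/4},\qquad\varepsilon_\nu=K_\nu^{-A},$$

$$s_{\nu+1}=s_\nu-2K_\nu^{-2},\qquad\rho_{\nu+1}=\varepsilon_\nu^{1/3}\rho_\nu,\qquad\eta_{\nu+1}=K_\nu^{-\tau-4}.$$

For large $N$, all the $s_\nu$ exceed $s_0/2$. We construct Hamiltonians

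$$H_\nu=\mathcal N_\nu+P_\nu,\qquad\mathcal N_\nu=e^\nu+\omega^\nu\cdot I+\sum\Omega_n^\nu z_n\bar z_n,$$

starting from $H_0=H$. Let $\mathcal I_0=\mathcal I$. Let $\mathcal I_{\nu+1}$ be the compact set of $\xi\in\mathcal I_\nu$ such that, for $|k|\le K_\nu^3$,

$$\operatorname{dist}(k\cdot\omega^\nu,\mathbb Z)\ge K_\nu^{-\tau_1}\quad\text{if }k\ne0, \tag{5.1}$$

$$|k\cdot\omega^\nu+l\cdot\Omega^\nu|\ge K_\nu^{-\tau}\quad\text{if }(k,l)\text{ is admissible}. \tag{5.2}$$

Write $\mathcal D_\nu=\mathcal D(s_\nu,\rho_\nu)$, and let $\mathcal O_\nu$ be the complex $\eta_\nu$-neighborhood of $\mathcal I_\nu$.

**Proposition 5.1.** *There is $A>2(b+1)(\tau+4)+2$, depending only on $d,b,\tau$, with the following property. If $N$ is large and $|P|_{s_0,1}\le\varepsilon_0$, then for every $\nu$ there is a real invariant $H_\nu$, holomorphic for $\xi\in\mathcal O_\nu$, such that:*

*(a) $|P_\nu|_{s_\nu,\rho_\nu}\le\varepsilon_\nu$.*

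*(b) $H_{\nu+1}=H_\nu\circ\Phi_\nu$, where $\Phi_\nu$ is real, symplectic and commutes with (4.1). It maps $\mathcal D_{\nu+1}$ into $\mathcal D(s_\nu-K_\nu^{-2},3\rho_\nu/4)$, and $|\Phi_\nu-\mathrm{id}|_{\rho_\nu}\le\varepsilon_\nu^{3/4}$.*

*(c) The increments $e^{\nu+1}-e^\nu$, $\omega^{\nu+1}-\omega^\nu$ and $p_n(\Omega_n^{\nu+1}-\Omega_n^\nu)$ are holomorphic and bounded by $C\varepsilon_\nu$ on $\mathcal O_\nu$.*

Identities involving $\mathcal N_\nu$ are understood at points with $\|Z\|_+<\infty$. The flows below preserve this set.

**Proof.** Assume that $H_\nu$ has been constructed, and drop the index $\nu$. Let $\sigma=K^{-2}$ and $\theta=\varepsilon^{1/3}$. Below, $c$ denotes exponents depending only on $d$ and $\tau$.

By (c) at the earlier steps and Cauchy's estimate, the $\xi$-derivatives of $\omega$ and $\Omega_n$ are bounded by $C$ on $\mathcal O_{\nu+1}$. The divisors in (5.2) therefore remain at least $\frac12K^{-\tau}$ there.

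Let $T$ consist of the terms of $P$ with $|k|\le K^3$ and degree at most two, where $Z$ has degree one and $I$ has degree two. Let $[T]$ be the part of $T$ with $k=0$ and $\alpha=\beta$. By Cauchy's estimate, the $k$-th Fourier coefficient of each homogeneous part of $T$ has norm at most $C\varepsilon e^{-s|k|}$. In particular, $\mathcal N_{\nu+1}=\mathcal N+[T]$ satisfies (c). The Taylor and Fourier remainders obey

$$|P-T|_{s-2\sigma,\theta\rho}\le C\theta\varepsilon+\theta^{-2}K^ce^{-K}\varepsilon\le C\theta\varepsilon. \tag{5.3}$$

We next solve $\{\mathcal N,G\}=[T]-T$. The bracket with $\mathcal N$ multiplies a monomial by $-i(k\cdot\omega+l\cdot\Omega)$, where $l=\beta-\alpha$. By invariance, every monomial of $T-[T]$ has an admissible pair $(k,l)$. So $G$ is obtained by dividing each coefficient by a number of modulus at least $\frac12K^{-\tau}$.

The norm of a term linear in $Z$ is equivalent to $\rho^{-1}$ times the $\|\cdot\|_+$ norm of its coefficients. The norm of a quadratic term with matrix $(T_{nn'})$ is equivalent to $\sup_{n'}\sum_np_n|T_{nn'}|$. Both expressions increase with the moduli of the coefficients. Summing over $k$ gives

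$$|T|_{s-\sigma,\rho}+|G|_{s-\sigma,\rho}\le K^c\varepsilon.$$

The function $G$ is real and invariant. For large $A$, Lemma 4.1 shows that its time one map $\Phi$ satisfies (b). Expanding in Lie series, $H\circ\Phi=\mathcal N_{\nu+1}+P_{\nu+1}$ with

$$P_{\nu+1}=(P-T)+\sum_{j\ge1}\frac{\operatorname{ad}_G^jP}{j!}+\sum_{j\ge1}\frac{\operatorname{ad}_G^j([T]-T)}{(j+1)!}.$$

By Lemma 4.1, the two sums have norm at most $K^c\varepsilon^2$ on $\mathcal D(s-2\sigma,\rho/2)$. Passing to the radius $\theta\rho$ costs at most a factor $\theta^{-2}$. With (5.3), we get

$$|P_{\nu+1}|_{s_{\nu+1},\rho_{\nu+1}}\le K^c\varepsilon^{4/3}\le\varepsilon^{5/4}=\varepsilon_{\nu+1},$$

provided $A\ge12c$. ∎

**Remark 5.2.** The constants are chosen in the following order. First come $b$, $B$ and $R_0$, then $\tau$ and $A$; none of these depends on $R$. We then put $R=\max(R_0,AB+2)$ and $A_0=AB+4$, and choose $N_0$ last. By (4.2), the hypothesis $|P|_{s_0,1}\le\varepsilon_0=N^{-AB}$ holds whenever $N\ge N_0$ and $\delta\le N^{-A_0}$.

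## 6. Measure Estimate

We show that $\mathcal I^*=\bigcap_\nu\mathcal I_\nu$ satisfies $\operatorname{meas}(\mathcal I\setminus\mathcal I^*)\le1/N$.

Multiply each increment in Proposition 5.1(c) by a cutoff which equals $1$ on $\mathcal I_\nu$, is supported within $\eta_\nu/2$ of it, and has $j$-th derivative $O(\eta_\nu^{-j})$. The product is a function on $\mathcal I$ with $C^{b+1}$ norm at most $C\varepsilon_\nu\eta_\nu^{-b-1}\le\varepsilon_\nu^{1/2}$.

Summing these products extends $e^\nu$, $\omega^\nu$ and $\Omega^\nu$ from $\mathcal I_\nu$ to $\mathcal I$. The extensions stay within $K_0^{-2}$ of $e$, $\omega$ and $\Omega$ in $C^{b+1}$, and $|\Omega_n^\nu-p_n|\le C/p_n$.

Let $(k,l)$ be as in Proposition 3.3 and let $G=k\cdot\omega^\nu+l\cdot\Omega^\nu$. Then, on $\mathcal I$,

$$\max_{1\le j\le b}|G^{(j)}|\ge\frac{|k|}{2K_0},\qquad\max_{1\le j\le b+1}|G^{(j)}|\le C|k|.$$

We can thus divide $\mathcal I$ into at most $CK_0$ intervals, on each of which one derivative of order between $1$ and $b$ has modulus at least $1/(4K_0)$.

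The classical sublevel estimate (see [R]) says that if $|G^{(j)}|\ge\beta$ on an interval, then the subset where $|G|\le\alpha$ has measure at most $C_j(\alpha/\beta)^{1/j}$. With $K=K_\nu$, it follows that for every constant $y$ and every $\alpha\le1/K$,

$$\operatorname{meas}\{\xi\in\mathcal I:|G-y|\le\alpha\}\le CK(K\alpha)^{1/b}. \tag{6.1}$$

In (5.1) there are at most $CK^{3d+3}$ vectors $k$, and for each of them at most $CK^3$ integers matter. By (6.1) and the choice of $\tau_1$, condition (5.1) removes a set of measure at most $CK^{-3}$.

Now consider (5.2), and put $M=K^{\tau_1+1}$.

- If $k=0$, then (3.4) forces $l=\pm(e_n+e_{-n})$, and (5.2) holds trivially.
- If $k\ne0$ and $p_n>M$ on the support of $l$, then $l\cdot\Omega^\nu$ is within $C/M$ of an integer. So (5.2) follows from (5.1).
- In the remaining case, one index in the support of $l$ has $p_n\le M$. The other, if present, is determined by (3.4) and the signs. There are at most $CK^{3d+3}M^D$ such pairs. By (6.1) and the choice of $\tau$, they remove a set of measure at most $CK^{-3}$.

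Altogether, $\operatorname{meas}(\mathcal I\setminus\mathcal I^*)\le C\sum_\nu K_\nu^{-3}\le1/N$.

## 7. Proof of Theorem 1.1

Fix $\xi\in\mathcal I^*$ and let $\Psi_\nu=\Phi_0\circ\dots\circ\Phi_{\nu-1}$.

Suppose that $|\Psi_\nu-\mathrm{id}|_1\le1$ on $\mathcal D_\nu$. By Cauchy's estimate, $D\Psi_\nu$ has norm at most $CK_\nu^2$ from $|\cdot|_{\rho_\nu}$ to $|\cdot|_1$ on $\mathcal D(s_\nu-K_\nu^{-2},3\rho_\nu/4)$. Proposition 5.1(b) then gives

$$|\Psi_{\nu+1}-\Psi_\nu|_1\le CK_\nu^2\varepsilon_\nu^{3/4}\le\varepsilon_\nu^{1/2}\quad\text{on }\mathcal D_{\nu+1}.$$

By induction, these bounds hold for all $\nu$. Hence $\psi_\nu(\varphi)=\Psi_\nu(\varphi,0,0)$ converges, for $|\operatorname{Im}\varphi|<s_0/2$, to a real analytic map $\psi$ with

$$|\psi(\varphi)-(\varphi,0,0)|_1\le2\varepsilon_0^{1/2}\le1/N. \tag{7.1}$$

The maps $\psi_\nu$ commute with the translations (4.1). Their components $z_n$ and $\bar z_n$ therefore contain only harmonics $k$ with $\sum k_in_i=\mp n$, for which $|k|\ge|n|/(CN)$. On the real torus these components decay exponentially in $n$, uniformly in $\nu$. So the convergence there also holds in $\|\cdot\|_+$.

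Since $\Psi_\nu$ is symplectic and $H\circ\Psi_\nu=H_\nu$,

$$X_H\circ\psi_\nu-\omega^\nu\cdot\partial_\varphi\psi_\nu=D\Psi_\nu\,X_{P_\nu}(\cdot,0,0)=O(K_\nu^4\varepsilon_\nu).$$

In the limit, $X_H\circ\psi=\omega^*\cdot\partial_\varphi\psi$, where $\omega^*=\lim\omega^\nu$. Thus $t\mapsto\psi(\omega^*t)$ is a solution.

Given $k\ne0$, take the first $\nu$ with $|k|\le K_\nu^3$. By (5.1) and Proposition 5.1(c),

$$|k\cdot\omega^*|\ge K_\nu^{-\tau_1}-CK_\nu^3\varepsilon_\nu\ge\tfrac12(K_0|k|)^{-\tau_1},$$

so $\omega^*$ is Diophantine.

Return to the original variables through (4.4) and (4.5). At the point $\psi(\varphi)$, let $\mathcal U_0(\varphi)$ be the value of $U$, and let $\delta\,\mathcal U_1(\varphi)$ be the value of $u'$ at $x=0$. Because $\psi$ commutes with translations, the solution has the form (1.2), and in particular it is real analytic in $(t,x)$. The bound (1.3), with $s=s_0/2$, follows from (7.1), from $J=\xi+O(\delta^2)$, and from $Y=(2p)^{-1/2}(1+O(1/p))$. The perturbation $g$ was already included in Proposition 4.2.

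Finally, $H\circ\psi=\lim e^\nu$. By Section 6, this limit extends to a function $e^*$ on $\mathcal I$ with $C^1$ norm $O(N^4)$. The energy of the solution is $h(\xi)+\delta^2e^*(\xi)$, which is within $1/N$ of $h$ in $C^1(\mathcal I)$. ∎

## Appendix

**Proof of Lemma 3.2.** Let $\|w\|_\sigma=\sum_k|\hat w(k)|e^{\sigma|k|}$. The operator $2p-i\partial$ has symbol $2p+\omega_0k$, so its inverse has norm at most $1/(2\operatorname{Im}p)$. For large $p_*$, the map

$$\phi\mapsto(2p-i\partial)^{-1}(q-\phi^2)$$

is a contraction of the unit ball of $\|\cdot\|_0$, with ratio at most $\frac12$. Its fixed point $\phi_\xi$ is holomorphic in $p$. The distance from $\phi_\xi$ to any smooth element of the ball is at most the norm of the residual of that element in (3.2).

Fix $\sigma>0$ such that $\|q\|_\sigma$ is bounded on $\mathcal I$. For an integer $L\ge1$, let $\sigma_r=\sigma(1-r/(2L))$. In (3.3), passing from $\sigma_r$ to $\sigma_{r+1}$ costs a factor $CL$ in the derivative, and the sum has at most $L$ terms when $r\le L$. By induction,

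$$\|w_r\|_{\sigma_r}\le C_1(C_2L)^{r-1}\qquad(1\le r\le L+1),$$

with $C_1,C_2$ independent of $L$.

Take $c=1/(eC_2)$ and $L=\lfloor c|p|\rfloor$. For large $p_*$, the sum $\sum_{r\le L}w_rp^{-r}$ has norm at most $2C_1/|p|\le1$. Its residual is

$$-2w_{L+1}p^{-L}+\sum_{r',r''\le L<r'+r''}w_{r'}w_{r''}p^{-r'-r''},$$

which has norm at most $CL^2e^{-L}\le Ce^{-c|p|/2}$. Taking means proves the lemma. ∎

**Proof of Lemma 3.4.** Put $x_\beta=1/y_\beta$. By the Cauchy–Binet formula, the determinant is a linear combination, with bounded coefficients, of the determinants $\det(x_\beta^{r'_\alpha})$ with $r'_1<\dots<r'_S\le R$. Only sequences with $r'_\alpha\ge r_\alpha$ for all $\alpha$ occur, and $r'=r$ has coefficient $1$.

Each of these determinants is the Vandermonde determinant $\mathcal V(x)$ times a Schur polynomial $s_{\lambda'}(x)$. The partition $\lambda'$ contains the partition $\lambda$ associated with $r$.

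Schur polynomials have nonnegative integer coefficients. By Pieri's rule [M, I.5], the product $(\sum x_\beta)^{|\lambda'|-|\lambda|}s_\lambda$ is a sum of Schur polynomials which includes $s_{\lambda'}$. Hence $0\le s_{\lambda'}(x)\le(S/N)s_\lambda(x)$ for $\lambda'\ne\lambda$.

For large $N$, the determinant therefore has modulus at least $\frac12|\mathcal V(x)|s_\lambda(x)$. Finally, $|x_\beta-x_{\beta'}|\ge M^{-2}$ for $\beta\ne\beta'$, $s_\lambda(x)\ge M^{-|\lambda|}$, and $|\lambda|\le\sum r_\alpha$. ∎
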